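\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bi}{\mathbf i}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\TT}{\mathbb T}
\newcommand{\tr}{\operatorname{tr}}

\title{The Ising model on triangulations of high genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve the ferromagnetic Ising model on random triangulations whose genus is proportional to their size. At every temperature and magnetic field we compute the free energy, and show that the decorated maps converge locally to a hyperbolic triangulation of the plane with a spatial Markov property. In zero field there is a second order phase transition. The critical temperature is an explicit function of the genus per face, and runs from the Boulatov--Kazakov value for planar maps to the Bethe value for the cubic tree.
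\end{abstract}

\section{Introduction}

A random planar map can be explored one face at a time, and what remains unexplored keeps a simple law. Angel and Ray \cite{AR} took this property as an axiom and classified the half planar triangulations that satisfy it. Besides limits of finite planar maps they found a hyperbolic phase. Following a conjecture of Benjamini and Curien, they proposed that this phase describes triangulations whose genus is linear in their size. Curien \cite{Cur} constructed the full plane analogue. These predictions are now theorems, due to Budzinski and Louf \cite{BL} in the plane and to Lions \cite{Lio} in the half plane, in both cases with loops allowed.

Those results concern uniform maps. Much of the interest in random maps comes from coupling them to statistical mechanics, and the basic example is the Ising model. On the sphere it was solved by Kazakov and Boulatov \cite{Kaz,BK}, who found a third order phase transition (see \cite{BS} for a combinatorial solution and \cite{AMS,CT} for local limits). When the genus is unconstrained, the dual of a triangulation is a random cubic graph, and the model behaves as on a tree \cite{DM,BRW}. Bousquet-M\'elou, Carrance and Louf \cite{BCL} began the study of the regime in between, where the genus is proportional to the size. To our knowledge the free energy, the critical temperature and the existence of a local limit have all been open in this regime. The goal of this work is to determine them.

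\subsection{Ising triangulations and the spatial Markov property}

A {\bf map} is a connected oriented surface obtained by gluing the sides of polygons in pairs. Loops and multiple edges are allowed. A map is {\bf rooted} if one side of one face is distinguished. An {\bf Ising triangulation} is a rooted map whose faces are triangles, each carrying a spin $+$ or $-$. Sides inherit the spin of their face. We write $f_\pm$ for the number of triangles of each spin, $f=f_++f_-$, $v$ for the number of vertices, and $d$ for the number of edges whose two sides have different spins. If $f=2n$ and the genus is $g$, then there are $3n$ edges and $v=n+2-2g$.

Fix an inverse temperature $\beta>0$ and a field $h\ge0$. Given $x>0$, put
\[
c=e^{-2\beta},\qquad \kappa=1-c^2,\qquad H=e^{2h},\qquad \lambda_\pm=\sqrt x\,e^{\pm h},
\]
and define the {\bf weight} of a map to be $w=\lambda_+^{f_+}\lambda_-^{f_-}c^{d}$. Let $Z_{n,g}x^n$ be the total weight of the Ising triangulations of genus $g$ with $2n$ faces, and let $Z_g(x)=\sum_nZ_{n,g}x^n$. Throughout, $(g_n)$ is a sequence with
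\[
g_n/n\to\theta\in(0,1/2),
\]
and $\PP_n$ is the probability measure proportional to $w$ on Ising triangulations of genus $g_n$ with $2n$ faces. It does not depend on $x$.

A {\bf patch} $P$ is a rooted closed disc obtained from finitely many triangles with spins by gluing some pairs of sides. The spins of the unglued sides form a cyclic word $\partial P$. In $w(P)$ only glued pairs count towards $d$. We write $P\subset T$ if $T$ can be obtained from $P$, keeping the root, by adding triangles and gluing more pairs of sides.

\begin{defn}
A probability measure on Ising triangulations of the plane is {\bf spatial Markov} with parameters $(x,\beta,h)$ if there is a function $C$ on cyclic words such that, for every patch $P$, the event $P\subset T$ has probability $w(P)\,C(\partial P)$.
\end{defn}

Under such a measure, the conditional law of the complement of $P$ depends only on $\partial P$. Triangulations of the plane are always locally finite and one-ended. {\bf Local convergence} means convergence in law of every ball around the root, together with its spins.

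\subsection{Main results}

Our first result locates the phase transition.

\begin{thm}\label{thm:phase}
Let $h=0$. Under $\PP_n$, the magnetization $|f_+-f_-|/2n$ and the energy $d/3n$ converge in probability to constants $m(\beta)$ and $\varepsilon(\beta)$, which are continuous in $\beta$. Let $\xi_\theta$ be the unique positive solution of the first equation below, and define $\beta_c$ by the second:
\begin{equation}\label{eq:critical}
1-2\theta=\frac{\xi_\theta\,(9+6\cosh\xi_\theta)}{(14+\cosh\xi_\theta)\sinh\xi_\theta},
\qquad
e^{2\beta_c}=1+2\sqrt{1+\frac{6}{\cosh^2(\xi_\theta/2)}}.
\end{equation}
Then $m(\beta)=0$ for $\beta\le\beta_c$ and $m(\beta)>0$ for $\beta>\beta_c$. As $\beta\downarrow\beta_c$, the ratio $m(\beta)/\sqrt{\beta-\beta_c}$ has a finite positive limit. The left and right derivatives of $\varepsilon$ at $\beta_c$ are finite and different.
\end{thm}

As $\theta$ increases from $0$ to $1/2$, the value $e^{2\beta_c}$ decreases from the planar critical point $1+2\sqrt7$ to the critical point $3$ of the cubic tree. The last assertion says that the specific heat jumps, which does not happen on the sphere. Thus any positive density of handles changes the order of the transition.

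The theorem follows from a solution in an arbitrary field. Let $r,\alpha_+,\alpha_-$ be the power series in $x$ that vanish at $0$ and satisfy, with $u_\pm=1-2\alpha_\pm$,
\begin{equation}\label{eq:planar}
r(u_+u_--c^2+2r)=c\kappa^3x,\qquad
cH^{\mp1}(\alpha_\pm-\alpha_\pm^2)-c^2\alpha_\mp-2ru_\mp=0.
\end{equation}
This is a form of the planar solution of \cite{BK}. Let $p$ be the largest real root of
\[
\Pi(p)=cHp^3-Hu_-p^2+u_+p-c,
\]
and define $E_\pm$ and $\xi>0$ by
\begin{equation}\label{eq:xi}
E_\pm=u_\pm-cp^{\mp1},\qquad 4r\cosh^2(\xi/2)=E_+E_-.
\end{equation}
We shall see that this makes sense on an interval $(0,x_c)$, where $x_c$ is the first point at which $E_+E_-=4r$. Finally, let
\begin{equation}\label{eq:nu}
\nu_\pm=\frac{E_\pm B_\pm\tanh(\xi/2)}{\kappa^3\lambda_\pm^2},\qquad
B_\pm=\alpha_\pm^2+\alpha_\pm E_\pm+\frac{E_\pm^2}3+rH^{\pm1}\Big(\frac{u_\mp}c-\frac{p^{\pm1}}3\Big),
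\end{equation}
and put $\nu=(\nu_++\nu_-)/2$ and $A=\nu-\xi$.

\begin{thm}\label{thm:free}
Let $\beta>0$ and $h\ge0$. The function $\Theta=A/2\nu$ is a decreasing homeomorphism from $(0,x_c)$ to $(0,1/2)$. If $\Theta(x)=\theta$, then
\[
Z_{n,g_n}=(2g_n)!\;A(x)^{-2g_n}\,x^{-n}\,e^{o(n)}.
\]
Moreover, $|f_+-f_-|/2n\to(\nu_+-\nu_-)/2\nu$ in probability under $\PP_n$.
\end{thm}

Our last result is the Ising analogue of the Benjamini--Curien conjecture.

\begin{thm}\label{thm:local}
Let $\beta>0$, $h\ge0$ and $\Theta(x)=\theta$. There is a spatial Markov measure $\TT=\TT_{\theta,\beta,h}$ with parameters $(x,\beta,h)$ such that the following holds. If $h>0$, or if $h=0$ and $\beta\le\beta_c$, then $\PP_n$ converges locally to $\TT$. If $h=0$ and $\beta>\beta_c$, then $\TT$ differs from its image $\TT^-$ under the spin flip, and $\PP_n$ converges locally to $\frac12(\TT+\TT^-)$.
\end{thm}

It follows that under $\TT$ the inverse degree of the root vertex has mean $(1-2\theta)/6<1/6$. In this sense the limit is hyperbolic. The function $C$ is determined by an explicit linear recursion, given in Section~\ref{sec:local}.

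\subsection{Other approaches to high genus}

In \cite{BL} the local limit is found first and the enumeration is deduced from it. That argument relies on the fact that undecorated Markov triangulations form a one-parameter family, so that the mean degree identifies the limit. Some of its steps have Ising counterparts. An analogue of the inequality used there for planarity and one-endedness is proved in \cite{BCL}, and Lions \cite{Lio} notes that his planarity argument should apply to decorated maps. With spins, however, one must also decide between competing phases and exclude mixtures of them. We work in the opposite order and begin with the enumeration.

In the physics literature, the growth of a genus expansion is predicted by linearizing the string equations around the planar solution \cite{EZ}. The solutions of the linear problem, called instantons, correspond to double points of the spectral curve \cite{KK}. Here these are the three roots of $\Pi$. We owe this picture to those works. What we add is a proof that the linearization is valid, the choice of the correct root, and the probabilistic consequences.

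\subsection{Linearization}

The numbers $Z_g(x)$ grow like $(2g)!$. Hence in a product of two generating series, one factor should carry all of the genus and the other should be planar. Extracting a coefficient of high genus then acts as a derivation, and turns polynomial identities into linear ones.

To make this precise one would normally need to know that ratios of nearby coefficients converge, as in \cite{CNW}, and no such information is available. Instead we average the coefficients around a \emph{peak}, which is an approximate maximum of the suitably normalized coefficients. The averaging weight varies slowly, so it supplies the ratios. We classify all peaks, and then show that every configuration of subexponential probability is close to one. The same argument, applied to the number of copies of a patch, gives the local limit.

\paragraph{Organization} Section~\ref{sec:prelim} collects exact identities and a priori bounds. In Section~\ref{sec:solution} we classify the peaks and prove Theorems~\ref{thm:free} and~\ref{thm:phase}. In Section~\ref{sec:local} we prove Theorem~\ref{thm:local}.

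%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}\label{sec:prelim}

We write $G_{\sigma\tau}=1$ if $\sigma=\tau$ and $G_{\sigma\tau}=c$ otherwise. The letter $K$ denotes a positive constant which may change from line to line.

\subsection{Enumeration of Ising maps}

For spins $\sigma_1,\dots,\sigma_j$, let
\[
F_{\sigma_1\dots\sigma_j}=\sum_Mw(M)\,t^{v(M)}\hbar^{2g(M)-2+j}.
\]
The sum is over maps made of triangles with spins and of $j$ labelled $1$-gons with spins $\sigma_1,\dots,\sigma_j$. We regard it as a formal series in $\lambda_\pm,c,t,\hbar$. Let $S$ be the substitution $t\mapsto t+\hbar$, and put
\begin{gather*}
a_\pm=(S-1)F_\pm,\qquad a'_\pm=S^{-1}a_\pm,\qquad b_\pm=F_{\pm\pm},\qquad R=F_{+-},\\
U_\pm=1-\kappa\lambda_\pm(a_\pm+a'_\pm).
\end{gather*}
None of these contains a negative power of $\hbar$, and $a_\pm,b_\pm,R$ have non-negative coefficients. The next proposition lists the classical Toda and string equations of the two-matrix model \cite{Meh,BK}. We include the derivation in order to fix the normalization.

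\begin{prop}\label{prop:string}
We have
\begin{align}
F_{++-}&=R\,(a_+-a'_+),\label{eq:s1}\\
c\,b_\mp&=R\,U_\pm,\label{eq:s2}\\
3\hbar\,\partial_{\lambda_\pm}F_\mp&=R\,\big(a_\pm^2+a_\pm a'_\pm+(a'_\pm)^2+(S^{-1}+1+S)b_\pm\big),\label{eq:s3}\\
a_\pm-ca_\mp&=\kappa\lambda_\pm\big(a_\pm^2+(1+S)b_\pm\big),\label{eq:s4}\\
c\kappa t&=R\,\big(U_+U_--c^2+\kappa^2\lambda_+\lambda_-(S+S^{-1})R\big).\label{eq:s5}
\end{align}
\end{prop}

\begin{proof}
Let $M_\pm$ be Hermitian $N\times N$ matrices with joint density proportional to $\exp(-\tr(M_+^2+M_-^2-2cM_+M_-)/2\kappa)$. Define the formal series in $\lambda_\pm,y_\pm$
\[
F(N)=\log\EE\exp\sum_\pm\tr\big(\lambda_\pm M_\pm^3/3+y_\pm M_\pm\big),
\]
and write $\partial_\pm=\partial/\partial y_\pm$. For $N=1$ call the variables $X_\pm$, and let $\langle\phi\rangle$ be the expectation of $\phi(X_+,X_-)$ times the exponential above. We use two classical facts. By Wick's formula \cite{Eyn}, $\partial_{\sigma_1}\cdots\partial_{\sigma_j}F(N)$ at $y=0$ equals $F_{\sigma_1\dots\sigma_j}$ at $t=N$, $\hbar=1$. By Mehta's formula \cite{Meh},
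\[
e^{F(N)}=\det\big(\langle X_+^iX_-^j\rangle\big)_{0\le i,j<N}\Big/\prod_{j<N}j!\,c^j.
\]
Hence there are monic polynomials $\pi^\pm_N(X_\pm)$ of degree $N$ with $\langle\pi_N^+\pi_{N'}^-\rangle=\mathsf h_N\mathbf 1_{N=N'}$, and $F(N)$ is $\sum_{j<N}\log\mathsf h_j$ up to a constant. Expand
\[
X_\pm\pi^\pm_N=\pi^\pm_{N+1}+a^\pm_N\pi^\pm_N+b^\pm_N\pi^\pm_{N-1}+\gamma^\pm_N\pi^\pm_{N-2}+\cdots,
\]
and let $R_N=\mathsf h_N/\mathsf h_{N-1}$. Then $\partial_\pm\log\mathsf h_N=a_N^\pm$. Thus $\partial_+F(N)=\sum_{j<N}a_j^+$, which is minus the coefficient of $X_+^{N-1}$ in $\pi_N^+$.

Suppose that a derivative $\partial$ inserts a factor $\phi$ in $\langle\cdot\rangle$. Differentiating $\langle\pi_N^+\pi_{N-1}^-\rangle=0$ gives
\[
\partial\partial_+F(N)=\langle\phi\,\pi_N^+\pi_{N-1}^-\rangle/\mathsf h_{N-1}.
\]
The choices $\phi=X_+$ and $\phi=X_-$ give $\partial_+^2F=b_N^+$ and $\partial_-\partial_+F=R_N$, in agreement with our notation. Applying $\partial_+$ to $R_N$ gives \eqref{eq:s1}. The choice $\phi=X_-^3/3$ gives \eqref{eq:s3} with the lower signs, and the upper signs follow by symmetry.

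At $y=0$, Gaussian integration by parts gives
\[
\kappa\big\langle(\pi_N^+)'\,\pi_{N'}^-\big\rangle=\big\langle(X_+-cX_--\kappa\lambda_+X_+^2)\,\pi_N^+\pi_{N'}^-\big\rangle,
\]
and likewise with the signs exchanged. For $N'=N+2$ this says $c\gamma_{N+2}^\mp=-\kappa\lambda_\pm R_{N+2}R_{N+1}$. For $N'=N+1$ and $N'=N$ it gives \eqref{eq:s2} and \eqref{eq:s4}. For $N'=N-1$ it says
\[
\kappa N=b_N^+\big(1-\kappa\lambda_+(a_N^++a_{N-1}^+)\big)-\kappa\lambda_+(\gamma_N^++\gamma_{N+1}^+)-cR_N,
\]
which is \eqref{eq:s5} after eliminating $b$ and $\gamma$.

The coefficients of all these series are polynomials in $N$ and $c$, so the identities hold formally at $\hbar=1$. By Euler's formula $v=2-2g+(f-j)/2$, and $\hbar$ is restored by substituting $N=t/\hbar$ and $\lambda_\pm\mapsto\sqrt\hbar\,\lambda_\pm$.
\end{proof}

\subsection{The planar solution}

For a series $Y$, let $\bar Y$ be its value at $t=1$, $\hbar=0$. By \eqref{eq:s2}, \eqref{eq:s4} and \eqref{eq:s5}, the series
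\begin{equation}\label{eq:dictionary}
r=\kappa^2x\bar R,\qquad\alpha_\pm=\kappa\lambda_\pm\bar a_\pm,\qquad u_\pm=\bar U_\pm=c\,\bar b_\mp/\bar R
\end{equation}
solve \eqref{eq:planar}. The Jacobian of \eqref{eq:planar} at the origin has determinant $c^2\kappa^2$, so this solution is unique. In particular $r$ and $\alpha_\pm$ have non-negative coefficients.

The equation $\Pi(p)=0$ is equivalent to $E_+=HpE_-$. If $h=0$ we write $u=u_+=u_-$, and then
\begin{equation}\label{eq:zerofield}
\begin{gathered}
\Pi(p)=(p-1)\big(cp^2+(c-u)p+c\big),\\
(u-c/p)(u-cp)=\begin{cases}(u-c)^2&\text{at the root $1$,}\\c(u+c)&\text{at the other two roots.}\end{cases}
\end{gathered}
\end{equation}
In this case the largest real root exceeds $1$ exactly when $u>3c$.

\begin{lem}\label{lem:planar}
There is $x_c\in(0,\infty)$ such that $r,\alpha_\pm$ converge on $[0,x_c]$, and $E_+E_->4r$ on $[0,x_c)$ with equality at $x_c$. On $[0,x_c)$ we have $E_\pm>0$ and $u_->c$, and the Jacobian of \eqref{eq:planar} in $(r,\alpha_+,\alpha_-)$ is invertible. If $h>0$, then $p$ is a simple root, and is the only root of $\Pi$ in $[1,\infty)$. The set of $(x,\beta,h)$ with $0<x<x_c$ is relatively open, and $p,\xi,\nu_\pm$ are continuous on it.
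\end{lem}

\begin{proof}
Let $x_0>0$ be the least radius of convergence of $r,\alpha_\pm$. Griffiths' inequality \cite{Gri} states that on a finite graph with non-negative couplings and fields, every spin has non-negative mean. Apply it, for each fixed map, to the spin of a $1$-gon. This gives $\bar a_+\ge\bar a_-$. With another $1$-gon fixed to $+$ it gives $\bar b_+\ge\bar R$, and the map made of two $1$-gons makes this strict. By \eqref{eq:dictionary},
\[
0<u_+\le u_-\le1,\qquad u_->c.
\]
Now \eqref{eq:planar} gives $r\le1/8$, and hence a bound on $x$. So $x_0<\infty$, all the series converge at $x_0$, and the inequalities hold there as well.

The roots $p=p_1,p_2,p_3$ of $\Pi$ have product $1/H$, and the real ones are positive. If $h>0$, then $\Pi(1)=(u_+-c)-H(u_--c)<0$. So an odd number of roots exceed $1$, and the product shows that this number is one. For every $h\ge0$ it follows that $p$ is the largest modulus of a root, and is therefore continuous in the coefficients.

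Since $u_-=c\sum p_i$ and $u_+=c\sum1/p_i$, we have for $\{i,j,j'\}=\{1,2,3\}$
\[
D_i:=(u_+-c/p_i)(u_--cp_i)=c^2\big(2+p_j/p_{j'}+p_{j'}/p_j\big).
\]
We claim that every real $D_i$ is at least $D_1$. For $h=0$ this follows from \eqref{eq:zerofield}. Let $h>0$. If $p_2,p_3$ are not real, then their modulus is less than $p_1$, so $D_2,D_3$ are not real. Otherwise let $p_1>p_2\ge p_3$. At the geometric mean of the roots,
\[
\Pi(H^{-1/3})=H^{-1/3}(u_+-H^{2/3}u_-)<0,
\]
so this mean exceeds $p_2$. Thus $1\le p_2/p_3\le p_1/p_2\le p_1/p_3$, which proves the claim.

The Jacobian of \eqref{eq:planar} is $\cJ(4r)$, where
\[
\cJ(D)=\begin{pmatrix}u_+u_-+D-c^2&-Du_-/2&-Du_+/2\\-2u_-&cu_+/H&D-c^2\\-2u_+&D-c^2&cHu_-\end{pmatrix}.
\]
The matrix $\cJ(D_i)$ annihilates the vector $((u_+-c/p_i)/2,\,Hp_i,\,1)$, and $\det\cJ$ is a cubic with leading coefficient $-1$. Hence $\det\cJ(D)=\prod(D_i-D)$ for generic $p_1,p_2,p_3$, and so for all of them. By the claim, the Jacobian is invertible whenever $D_1>4r$.

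At $x=0$ we have $E_+=1-c/p>0$ and $D_1=E_+^2/(Hp)>4r$. If $D_1>4r$ on all of $[0,x_0]$, then the implicit function theorem continues the three series past $x_0$, contradicting Pringsheim's theorem. So $D_1-4r$ has a first zero $x_c\le x_0$, and $E_\pm$ cannot vanish before it.

Finally, for any $\eta>0$, a small enough change of $(\beta,h)$ changes the weight of every map by a factor at most $e^{\eta(f+1)}$. Thus the series converge locally uniformly where $x<x_0$, which gives the last assertion.
\end{proof}

\subsection{Factorial growth}

Define $\rho=\rho(x)$ by $1/\rho=\limsup_g\big(Z_g(x)/(2g)!\big)^{1/2g}$.

\begin{lem}\label{lem:gevrey}
For $0<x<x_c$, every $Z_g(x)$ is finite and $0<\rho(x)<\infty$. The function $-\log\rho$ is convex in $\log x$, and in particular continuous.
\end{lem}

\begin{proof}
There are $2(6g-3)!/(12^gg!(3g-2)!)$ rooted triangulations of genus $g$ with one vertex \cite{WL}, each with $4g-2$ faces. Hence $\rho<\infty$. Convexity holds for each $\log Z_g$ and passes to the upper limit.

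For the upper bound on $Z_g$, set $\lambda_\pm=e^{\pm h}$, and write
\[
V=(\kappa^2R,\ \kappa\lambda_+a_+,\ \kappa\lambda_-a_-)=\sum_k\hbar^kV_k(t).
\]
The $V_k$ have non-negative coefficients, and $V_0=(r,\alpha_+,\alpha_-)(t)$ by Euler's formula. After eliminating $b_\pm$, equations \eqref{eq:s4} and \eqref{eq:s5} form a polynomial system in $t,V,SV,S^{-1}V$ which reduces to \eqref{eq:planar} at $\hbar=0$. At order $k\ge1$ it expresses $\cJ V_k$ as a polynomial in $V_0,\dots,V_{k-1}$ and their derivatives, where $\cJ=\cJ(4r(t))$. By Lemma~\ref{lem:planar} and induction, $V_k$ is analytic along $[0,x_c)$. By Pringsheim's theorem it converges there.

We now use Nagumo norms, as in \cite{CRSS}. Fix a disc centred at $t=x$, on whose closure $V_0$ and $\cJ^{-1}$ are analytic, and let $\Delta(t)$ be the distance to its boundary. Series with coefficients analytic in the disc and finite norm
\[
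\Big\|\sum\hbar^kY_k\Big\|=\sum_k\frac{\eta^k}{k!}\sup_t\Delta(t)^k|Y_k(t)|
\]
form a Banach algebra. Cauchy's estimate on a circle of radius $\Delta(t)/(k+1)$ gives
\[
\sup\Delta^{k+1}|Y_k'|\le e(k+1)\sup\Delta^k|Y_k|.
\]
So $\hbar\partial_t$ has operator norm at most $e\eta$, and $S^{\pm1}-1$ has norm $O(\eta)$.

Multiply the system by $\cJ^{-1}$. For $Y=V-V_0$ it becomes a fixed point equation $Y=\Phi(Y)$ on series with no $\hbar^0$ term. On the ball of radius $\delta\le1$, the map $\Phi$ has size $O(\eta+\delta^2)$ and Lipschitz constant $O(\eta+\delta)$. Taking $\delta$ and then $\eta$ small, it is a contraction of that ball. The coefficients of its fixed point obey the same recursion as the $V_k$, so $V_k(x)\le K^{k+1}k!$.

Inserting in the root edge a fixed planar piece containing two $1$-gons shows that $Z_g(x)\le K^{g+1}[\hbar^{2g}]R(x)$. Hence $Z_g(x)$ is finite and $\rho>0$.
\end{proof}

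%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Solution of the model}\label{sec:solution}

\subsection{Classification of peaks}

Fix $x\in(0,x_c)$. The {\bf index} of an Ising triangulation is $\bi=(f_+,f_-,d,k)$, where $k=2g$. We use the $\ell^1$ norm on indices, so $|\bi|\le4f$ for a triangulation. Let $Z(\bi)$ be the total weight of the triangulations of index $\bi$. For $s\in[\rho,3\rho/2]$ put
\[
z_s(\bi)=Z(\bi)\,s^k/k!.
\]
By Lemma~\ref{lem:gevrey} at a slightly larger $x$, there is $\delta>0$ such that
\begin{equation}\label{eq:apriori}
\sum_\bi Z(\bi)\frac{(s/2)^k}{k!}e^{\delta|\bi|}<\infty.
\end{equation}

\begin{defn}
A sequence of indices $\bi_l$, with last coordinates $k_l\to\infty$, is a {\bf peak} of slope $s$ if for some $\delta_l\to0$,
\begin{equation}\label{eq:peak}
z_s(\bi)\le z_s(\bi_l)\,e^{\delta_l|\bi-\bi_l|}\qquad\text{whenever }k\le k_l+k_l^{2/3}.
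\end{equation}
\end{defn}

We may and do assume $\delta_l\ge k_l^{-1/3}$. Taking a fixed $\bi$ in \eqref{eq:peak} gives $z_s(\bi_l)\ge e^{-o(|\bi_l|)}$, and then \eqref{eq:apriori} gives $|\bi_l|=O(k_l)$. Hence along a subsequence of any peak,
\begin{equation}\label{eq:limits}
\frac s{k_l}\,(f_+,f_-,d,v)\longrightarrow(\nu_+,\nu_-,\zeta,\xi)
\end{equation}
for some finite limits. The next proposition justifies the reuse of these letters.

\begin{prop}\label{prop:peaks}
Suppose that \eqref{eq:limits} holds for a peak of slope $s\in[\rho,3\rho/2]$. Then $\xi>0$ and $\nu_\pm$ are given by \eqref{eq:xi} and \eqref{eq:nu}, with $p$ replaced by some positive root $p'$ of $\Pi$, and $s=\nu-\xi$. With the same replacement, $\zeta$ is determined by
\begin{equation}\label{eq:zeta}
\mu_\pm-c\mu_\mp=\kappa\lambda_\pm(3\nu_\pm+3c^2\nu_\mp+\kappa\zeta),\qquad
\mu_\pm=\frac{E_\pm\tanh(\xi/2)}{\kappa\lambda_\pm}.
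\end{equation}
If $f_+\ge f_-$ along the peak, then $p'\ge1$. If $h>0$, then eventually $f_+\ge f_-$, so that $p'=p$ and $s=A(x)$.
\end{prop}

To prove this we construct a derivation from the peak. Define
\begin{equation}\label{eq:weight}
\varphi_l(\bi)=\frac{s^k}{k!}\,e^{-2\delta_l|\bi-\bi_l|}\,\mathbf 1\{k\le k_l+k_l^{2/3}\},\qquad
\Lambda_l=\frac{k_l^2}{s^2}\sum_\bi\frac{Z(\bi)}{3f}\varphi_l(\bi).
\end{equation}
By \eqref{eq:peak},
\begin{equation}\label{eq:decay}
Z(\bi)\varphi_l(\bi)\le Z(\bi_l)\varphi_l(\bi_l)\,e^{-\delta_l|\bi-\bi_l|}.
\end{equation}
For non-negative vectors $\bi,\bi'$ with last coordinates $k,k'$ we also have
\begin{equation}\label{eq:shift}
\varphi_l(\bi+\bi')\le\varphi_l(\bi)\,e^{2\delta_l|\bi'|}\,\frac{s^{k'}k!}{(k+k')!}.
\end{equation}
For fixed $\bi'$, the ratio of the two sides of \eqref{eq:shift} tends to $1$ uniformly over $|\bi-\bi_l|\le k_l^{1/2}$.

Let $Y$ be a power series in $\lambda_+,\lambda_-,c,\hbar$. Let $Y(\bi)$ be its term with exponents $\bi$, evaluated at our values of $\lambda_\pm,c$ and at $\hbar=1$. We call $Y$ {\bf tame} if
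\begin{enumerate}
\item[(i)] $\sum|Y(\bi)|\frac{(s/2)^k}{k!}e^{\delta|\bi|}<\infty$ for some $\delta>0$;
\item[(ii)] $\sum|Y(\bi)|\varphi_l(\bi)=O(\Lambda_l)$, and for every $\eta>0$ the terms with $|\bi-\bi_l|>\eta k_l^{1/2}$ contribute $o(\Lambda_l)$;
\item[(iii)] the limit $\cD Y=\lim_l\Lambda_l^{-1}\sum Y(\bi)\varphi_l(\bi)$ exists.
\end{enumerate}
Applying \eqref{eq:decay} at a fixed index shows that polynomials are tame, with $\cD Y=0$.

\begin{lem}\label{lem:product}
If $Y_1,Y_2$ are tame, then so is $Y_1Y_2$, and $\cD(Y_1Y_2)=\bar Y_2\,\cD Y_1+\bar Y_1\,\cD Y_2$.
\end{lem}

\begin{proof}
Property (i) follows from $(k+k')!\ge k!\,k'!$. Split the sum $\sum Y_1(\bi)Y_2(\bi')\varphi_l(\bi+\bi')$ according to whether $k'\le k$ or $k'>k$. In the first part $\binom{k+k'}{k'}\ge2^{k'}$. So by \eqref{eq:shift} and (ii), the sum of absolute values over $\bi$ is at most
\[
K\Lambda_l\,|Y_2(\bi')|\,\frac{(s/2)^{k'}}{k'!}\,e^{2\delta_l|\bi'|}.
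\]
By (i) we may divide by $\Lambda_l$ and use dominated convergence in $\bi'$. For fixed $\bi'$, only indices with $|\bi-\bi_l|\le\eta k_l^{1/2}$ matter. There $\varphi_l(\bi+\bi')/\varphi_l(\bi)$ tends uniformly to $1$ if $k'=0$, and to $0$ otherwise. So the first part contributes $\bar Y_2\,\cD Y_1$. The second part is symmetric, and the same argument with absolute values proves (ii).
\end{proof}

Define $\mu_\pm$ by the first equation of \eqref{eq:zeta}, that is,
\begin{equation}\label{eq:mu}
\mu_\sigma=\sum_\tau G_{\sigma\tau}\lambda_\tau(3\nu_\tau+3c^2\nu_{-\tau}+\kappa\zeta).
\end{equation}

\begin{lem}\label{lem:tame}
The following series, taken at $t=1$, are tame, and for $i\in\{-1,0,1\}$ we have
\begin{gather*}
\cD S^iF_{\sigma\tau}=e^{i\xi}\mu_\sigma\mu_\tau,\qquad
\cD F_{++-}=\mu_+^2\mu_-,\qquad
\cD(\hbar\lambda_\pm\partial_{\lambda_\pm}F_\mp)=\nu_\pm\mu_\mp,\\
\cD a_\pm=(e^\xi-1)\mu_\pm,\qquad\cD a'_\pm=(1-e^{-\xi})\mu_\pm.
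\end{gather*}
\end{lem}

\begin{proof}
We use the usual insertion of a $1$-gon (cf.\ \cite{BL,BCL}). Open an oriented edge into a $2$-gon and attach a loop inside it at the origin. This creates a $1$-gon and a triangle, and preserves $v$ and $g$. Suppose the edge has spins $\sigma',\sigma''$, the $1$-gon has spin $\sigma$ and the triangle has spin $\tau$. The weight is then multiplied by $\lambda_\tau G_{\sigma\tau}G_{\sigma'\tau}G_{\tau\sigma''}/G_{\sigma'\sigma''}$. A triangulation has $3f_\tau-d$ oriented edges of type $\tau\tau$, and $2d$ of mixed type. Summing over the edge and over $\tau$ therefore gives the factor
\[
L_\sigma=\sum_\tau G_{\sigma\tau}\lambda_\tau(3f_\tau+3c^2f_{-\tau}+\kappa d).
\]
With finitely many exceptions, every map with $j\le3$ labelled $1$-gons arises in a unique way from an unrooted triangulation by $j$ successive insertions. Each insertion changes the numbers of edges of each type by a bounded amount. Thus, up to finitely many terms,
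\[
S^iF_{\sigma_1\dots\sigma_j}=\sum_\bi\frac{Z(\bi)\hbar^k}{3f}\;\hbar^{j-2}\,Q_\bi\,(1+i\hbar)^v.
\]
Here $Z(\bi)$ is read as a monomial, and $Q_\bi$ is a polynomial in $\lambda_\pm,c,f_\pm,d$. It has degree $j$ in $(f_\pm,d)$, with top degree part $L_{\sigma_1}\cdots L_{\sigma_j}$. The series $a_\pm,a'_\pm$ are differences of two such expressions with $j=1$, in which the factor $\hbar^{-1}$ cancels. The series $\hbar\lambda_\pm\partial_{\lambda_\pm}F_\mp$ has the same form with $j=2$, $i=0$ and top degree part $f_\pm L_\mp$.

Expand the binomial and apply \eqref{eq:shift}. For $j=1$ use also $\binom v{k'+1}\le v\binom v{k'}$. The absolute contribution of $\bi$ to the sum in (ii) is at most $Z(\bi)\varphi_l(\bi)$ times a polynomial in $|\bi|$ times
\begin{equation}\label{eq:binomial}
\sum_{k'}\binom v{k'}\frac{K^{k'}k!}{(k+k')!}\le\exp\min\Big\{\frac{Kv}{k+1},\,2\sqrt{Kv}\Big\}.
\end{equation}
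The second bound in \eqref{eq:binomial} is subexponential in $|\bi|$, so the same expansion and \eqref{eq:apriori} prove (i).

If $|\bi-\bi_l|\le k_l/2$, then the first bound in \eqref{eq:binomial} is $O(1)$. Otherwise $v=O(|\bi-\bi_l|)$, and for large $l$ the second bound is at most $e^{\delta_l|\bi-\bi_l|/2}$, because $\delta_l\ge k_l^{-1/3}$. By \eqref{eq:decay}, the indices with $|\bi-\bi_l|>\eta k_l^{1/2}$ therefore contribute at most $\Lambda_lk_l^K\exp(-\eta k_l^{1/6}/2)$.

For the remaining indices, \eqref{eq:limits} holds uniformly. Each factor $\hbar$ multiplies $\varphi_l$ by $(1+o(1))s/k_l$. Moreover $sL_\sigma/k_l\to\mu_\sigma$ and $\binom v{k'}(s/k_l)^{k'}\to\xi^{k'}/k'!$, and the normalized terms are dominated by $K^{k'+1}/k'!$. This proves (ii) and (iii), with the stated values.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:peaks}]
Euler's formula gives $s=\nu-\xi$. In particular $\nu>0$, so $\mu_\pm>0$. Apply $\cD$ to \eqref{eq:s1}, to \eqref{eq:s2}, and to $\lambda_\pm$ times \eqref{eq:s3}. The two lemmas give
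\begin{align}
\mu_+\mu_-&=4\bar R\sinh^2(\xi/2),\label{eq:l1}\\
c\mu_\mp^2&=u_\pm\mu_+\mu_--2\kappa\lambda_\pm\bar R\mu_\pm\sinh\xi,\label{eq:l2}\\
3\nu_\pm\mu_\mp/\lambda_\pm&=3(\bar a_\pm^2+\bar b_\pm)\mu_+\mu_-+\bar R\big(6\bar a_\pm\mu_\pm\sinh\xi+(1+2\cosh\xi)\mu_\pm^2\big).\label{eq:l3}
\end{align}
By \eqref{eq:l1}, $\xi>0$. Put $p'=\mu_+/\mu_-$ and $E_\pm=u_\pm-c(p')^{\mp1}$. Dividing \eqref{eq:l2} by $\mu_+\mu_-$ and using \eqref{eq:l1}, we find
\[
E_\pm=2\kappa\lambda_\pm\bar R\sinh(\xi)/\mu_\mp=\kappa\lambda_\pm\mu_\pm\coth(\xi/2).
\]
This is the second equation of \eqref{eq:zeta}. The ratio of these two identities is $E_+=Hp'E_-$, so $\Pi(p')=0$. Their product is \eqref{eq:xi}.

Now multiply \eqref{eq:l3} by $\kappa^2\lambda_\pm^2/(3\mu_+\mu_-)$. By \eqref{eq:dictionary},
\[
\frac{\kappa^2\lambda_\pm\nu_\pm}{\mu_\pm}=\alpha_\pm^2+\frac{rH^{\pm1}u_\mp}c+\alpha_\pm E_\pm+\frac{4\cosh^2(\xi/2)-1}3\,r(Hp')^{\pm1}.
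\]
Since $4r\cosh^2(\xi/2)(Hp')^{\pm1}=E_\pm^2$, the right side is $B_\pm$. This proves \eqref{eq:nu}.

If $f_+\ge f_-$, then \eqref{eq:mu} and $\lambda_+\ge\lambda_-$ give $\mu_+\ge\mu_-$, so $p'\ge1$. Exchanging $f_+$ and $f_-$ multiplies $Z(\bi)$ by $e^{2h(f_--f_+)}$, and moves the index by $2|f_+-f_-|$. So \eqref{eq:peak} forces $f_+\ge f_-$ once $\delta_l<h$. Then $p'=p$ by Lemma~\ref{lem:planar}.
\end{proof}

\subsection{Existence}

From now on $\xi,\nu_\pm,\zeta,A$ denote the functions of $x$ defined with the largest root $p$. We produce peaks by the argument behind Ekeland's variational principle \cite{Eke}.

\begin{lem}\label{lem:ekeland}
Suppose that $k_l^0\to\infty$ and $z_\rho(\bi_l^0)\ge e^{-o(k_l^0)}$. Then there is a peak of slope $\rho$ with $|\bi_l-\bi_l^0|=o(k_l^0)$. If $h=0$ and $f_+\ge f_-$ at $\bi_l^0$, then we may take $f_+\ge f_-$ at $\bi_l$.
\end{lem}

\begin{proof}
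For every $\eta>0$ we have $z_\rho(\bi)\le K_\eta e^{\eta k}$. Hence for fixed $\delta>0$, the function $z_\rho(\bi)e^{-\delta|\bi-\bi_l^0|}$ attains its maximum. Comparing with $\bi_l^0$, any maximizer satisfies
\[
(\delta-\eta)|\bi-\bi_l^0|\le\eta k_l^0+o(k_l^0).
\]
As $\eta$ is arbitrary, it lies within $o(k_l^0)$ of $\bi_l^0$. This remains true if $\delta=\delta_l\to0$ slowly enough. The triangle inequality then gives \eqref{eq:peak}. For the last claim, sorting $(f_+,f_-)$ preserves $z_\rho$ and does not increase the distance to $\bi_l^0$.
\end{proof}

\begin{prop}\label{prop:growth}
For $h\ge0$ and $0<x<x_c$ we have $Z_g(x)=(2g)!\,A(x)^{-2g}e^{o(g)}$. Moreover $A$ is continuously differentiable, and $-xA'(x)=\nu(x)$.
\end{prop}

\begin{proof}
Assume first that $h>0$. By \eqref{eq:apriori}, for a large constant $K$ the indices with $|\bi|>Kk$ contribute $O(e^{-k})$ to $Z_{k/2}(x)\rho^k/k!$. There are polynomially many other indices. So by the definition of $\rho$ there is a sequence as in Lemma~\ref{lem:ekeland}, and hence a peak of slope $\rho$. Proposition~\ref{prop:peaks} gives $\rho=A$.

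To turn the upper limit into a limit, fix $s\in(A,3A/2]$. Let $\bi_g$ maximize $z_s$ subject to $k\le2g$. The function $z_s$ is unbounded, so $k_g\to\infty$ and eventually $z_s(\bi_g)\ge1$. If $k_g+k_g^{2/3}\le2g$ infinitely often, then we have a peak of slope $s\ne A$, which is impossible. So $2g-k_g=O(g^{2/3})$. Inserting a fixed piece of genus one in the root edge gives $Z_{g+1}(x)\ge Z_g(x)/K$. Therefore
\[
Z_g(x)\ge K^{-O(g^{2/3})}\,k_g!\,s^{-k_g}=(2g)!\,s^{-2g}e^{o(g)}.
\]
Letting $s\downarrow A$ proves the first claim.

Next take a peak of slope $A(x)$. Along it $z_A(\bi_l)\ge e^{-o(k_l)}$ and $f/2k_l\to\nu/A$. For any $x'\in(0,x_c)$ we have $Z(\bi_l)(x'/x)^{f/2}\le Z_{k_l/2}(x')$. Hence
\begin{equation}\label{eq:subgradient}
\frac{\nu(x)}{A(x)}\log\frac{x'}x\le\log\frac{A(x)}{A(x')}.
\end{equation}

In zero field, $Z_g(x)$ lies between the values of $Z_g(xe^{-2h})$ and $Z_g(xe^{2h})$ in field $h$. By the continuity in Lemma~\ref{lem:planar}, the first claim and \eqref{eq:subgradient} extend to $h=0$.

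Finally, \eqref{eq:subgradient} says that $\nu/A$ is a subgradient of the convex function $-\log A$ of $\log x$. A continuous subgradient is the derivative.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
By Proposition~\ref{prop:growth}, $1/2\Theta$ is the derivative of $-\log A$ in $\log x$. So $\Theta$ is continuous and non-increasing. It takes values in $(0,1/2)$, since $A>0$ and $\xi>0$.

As $x\to0$, $\nu$ is of order $1/x$ and $\xi\sim\log(1/x)$, so $\Theta\to1/2$. As $x\to x_c$, we have $\xi\to0$, and hence $\nu\to0$ and $A\to0$. Thus $-\log A$ blows up, its derivative is unbounded, and $\Theta\to0$.

If $h>0$, then $\Theta$ is analytic. If $h=0$, then $u$ is strictly decreasing in $x$, and $\Theta$ is analytic except possibly at the single point where $u=3c$. The limits at the endpoints show that $\Theta$ is not constant on either piece. So it is strictly decreasing.

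The upper bound on $Z_{n,g_n}$ follows from $Z_{n,g}\le x^{-n}Z_g(x)$. For the lower bound fix $x'<x$, and choose a random size $n'$ with probability $Z_{n',g}(x')^{n'}/Z_g(x')$. By Proposition~\ref{prop:growth} and Chernoff's bound, $n'/g\to1/\Theta(x')$ in probability. So for $g=g_n$ there is $n'\sim g/\Theta(x')$ with
\[
Z_{n',g}=(2g)!\,A(x')^{-2g}(x')^{-n'}e^{o(n)},
\]
and eventually $n'<n$. Inserting two $+$ triangles in the root edge gives $Z_{n+1,g}\ge c^2Z_{n,g}$. Hence $Z_{n,g}\ge c^{2(n-n')}Z_{n',g}$, and we let $x'\uparrow x$.

The statement on the magnetization is contained in the following corollary.
\end{proof}

Let $\PP_n^+$ be $\PP_n$ if $h>0$, and $\PP_n$ conditioned on $f_+\ge f_-$ if $h=0$. A sequence of indices, defined for infinitely many $n$, is {\bf likely} if its $\PP_n^+$-probability is $e^{-o(n)}$. There are polynomially many indices, so convergence along all likely sequences implies convergence in probability.

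\begin{corollary}\label{cor:likely}
Let $\Theta(x)=\theta$. Along any likely sequence, $(f_+,f_-,d)/n\to(\nu_+,\nu_-,\zeta)/\nu$. Moreover $\nu_+\ge\nu_-$.
\end{corollary}

\begin{proof}
By the asymptotics of $Z_{n,g_n}$, a likely sequence satisfies the hypothesis of Lemma~\ref{lem:ekeland}. So it lies within $o(n)$ of a peak of slope $A$ with $f_+\ge f_-$. By Proposition~\ref{prop:peaks}, each subsequential limit corresponds to a root $p'\ge1$, and we need only show that $p'=p$.

The only other possibility is $h=0$, $u>3c$ and $p'=1$. By \eqref{eq:zerofield}, the roots $1$ and $p$ then give different values of $\xi$. But Euler's formula gives $Av/k\to A(1-2\theta)/2\theta=\nu-A$, which is the value belonging to $p$.
\end{proof}

\subsection{The phase transition}

In zero field the solution simplifies. Write $\alpha=\alpha_\pm$, and put
\[
q=u/c>1,\qquad y=r/c^2,\qquad\chi=\cosh\xi,\qquad\psi=(e^{2\beta}-1)^2.
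\]
Equations \eqref{eq:planar}, \eqref{eq:xi} and \eqref{eq:zerofield} become
\begin{equation}\label{eq:qy}
\begin{gathered}
\kappa^3x=c^3y(q^2-1+2y),\qquad\psi=(q-1)^2+8qy,\\
4y\cosh^2(\xi/2)=\min\{(q-1)^2,\,q+1\}.
\end{gathered}
\end{equation}
The second of these is equivalent to $\alpha^2+c(q-1)\alpha=2qr$. If $q\le3$, then $p=1$ and $E_\pm=c(q-1)$. If $q\ge3$, then $q=1+p+1/p$ and $E_\pm=c(1+p^{\pm1})$. Substituting in \eqref{eq:nu} gives $E_+B_++E_-B_-=c^2(E_++E_-)J/3$, where
\begin{equation}\label{eq:explicit}
\begin{aligned}
J&=\psi+(q-1)y,&\qquad\nu&=\frac{9q+1+2\chi}{3\big((q+1)\chi+2q\big)}\sinh\xi&\qquad&\text{if }q\le3,\\
J&=\psi+2y+q-3,&\nu&=\frac{5q-1+(q-2)\chi}{3\big((q-1)\chi+q\big)}\sinh\xi&&\text{if }q\ge3.
\end{aligned}
\end{equation}
Similarly $\nu_+=\nu_-$ if $q\le3$, while for $q\ge3$,
\begin{equation}\label{eq:magnet}
E_+B_+-E_-B_-=c\sqrt{(q+1)(q-3)}\,\Big(\alpha^2+c(q+1)\alpha+\frac{c^2q(q+1)+2qr}3\Big).
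\end{equation}
Adding the two equations for $\zeta$ in \eqref{eq:zeta} gives
\begin{equation}\label{eq:energy}
\frac\zeta{3\nu}=\frac{1-c}{c^2J}-\frac{1+c^2}{1-c^2}.
\end{equation}

\begin{remark}
As $\beta\to0$ we have $q\to1$. The relation $1-2\theta=\xi/\nu$ then becomes $1-2\theta=3\xi\coth(\xi/2)/(5+\cosh\xi)$. This is the relation found in \cite{BL} for uniform triangulations, their parameter $h$ being $1/(4\cosh^2(\xi/2))$.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:phase}]
Corollary~\ref{cor:likely} gives the convergence, with $m=(\nu_+-\nu_-)/2\nu$ and $\varepsilon=\zeta/3\nu$. Fix $\theta$. The function $\Theta$ is jointly continuous and strictly monotone in $x$, so $x$ and all the quantities above are continuous in $\beta$. By \eqref{eq:magnet}, $m>0$ exactly when $q>3$.

At $q=3$ both formulas for $\nu$ reduce to
\[
\nu_*(\xi)=\frac{(14+\chi)\sinh\xi}{9+6\chi},\qquad\text{with}\qquad\nu_*'-1=\frac{2(\chi-1)^3}{3(2\chi+3)^2}.
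\]
The function $(\nu_*'-1)/\xi$ is positive and increasing. It follows that $\nu_*/\xi$ increases from $1$ to $\infty$, so $\xi_\theta$ is well defined. Integrating from $0$ to $\xi$ also gives $\nu_*/\xi-1\le(\nu_*'-1)/2$, that is,
\begin{equation}\label{eq:convex}
\nu_*'-\nu_*/\xi\ge(\nu_*'-1)/2>0.
\end{equation}

If $q=3$, then $1-2\theta=\xi/\nu$ forces $\xi=\xi_\theta$, and \eqref{eq:qy} forces $\beta=\beta_c$. For small $\beta$ we have $q<1/c<3$. For large $\beta$ we have $q>3$, since $q\le3$ implies $y<1$ and $\psi<28$. By continuity, $q-3$ has the sign of $\beta-\beta_c$.

Now consider either side of $\beta_c$. By \eqref{eq:convex} and the implicit function theorem, the equation $\nu(q,\xi)=\xi/(1-2\theta)$ defines $\xi$ as an analytic function of $q$ near $3$. Let a dot denote the derivative in $q$ along this curve, at $q=3$. Then $\dot\xi=-\partial_q\nu/(\nu_*'-\nu_*/\xi)$. Differentiating \eqref{eq:explicit} at $q=3$ gives
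\[
\tanh(\xi/2)\,\partial_q\nu=\begin{cases}-(\nu_*'-1)/4&\text{on the side }q\le3,\\ \phantom{-}(\nu_*'-1)/2&\text{on the side }q\ge3.\end{cases}
\]
By \eqref{eq:qy} and \eqref{eq:convex}, we get $\dot y/y=1-\tanh(\xi/2)\dot\xi\ge1/2$ on the first side, and $\dot y/y=1/4-\tanh(\xi/2)\dot\xi>0$ on the second. In both cases $\dot\psi=4+8y+24\dot y>0$. So $q$ has a finite positive one-sided derivative in $\beta$ on each side of $\beta_c$. With \eqref{eq:magnet}, this gives the square root behaviour of $m$.

Finally, \eqref{eq:qy} and \eqref{eq:explicit} give
\[
12J-13\psi=-(q-1)^2+(q-3)\cdot\begin{cases}4y&\text{if }q\le3,\\12-8y&\text{if }q\ge3.\end{cases}
\]
The two derivatives at $q=3$ are $-4(1-y)$ and $8(1-y)$, and $y<1$ there. So $dJ/d\psi$ is less than $13/12$ on one side and greater on the other. By \eqref{eq:energy}, the one-sided derivatives of $\varepsilon$ differ.
\end{proof}

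%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Local limits of finite maps}\label{sec:local}

In this section we prove Theorem~\ref{thm:local}, with $x$ fixed by $\Theta(x)=\theta$. The plan is to linearize Tutte's equation around a peak. The linear equation has only one solution compatible with Corollary~\ref{cor:likely}, which gives convergence of the density of each patch. The same equation says that the planar outcomes of a peeling step have total probability one. So no separate argument for planarity or one-endedness is needed.

\subsection{Densities of patches}

For a word $\omega$ in $\{+,-\}$, let $\cM(\omega)$ be the set of maps made of triangles with spins and of one rooted external face, whose sides carry the letters of $\omega$. Let $\cM(\emptyset)$ consist of a single vertex. Replacing a patch $P$ by one face is a bijection from the triangulations $T\supset P$ to the maps $M\in\cM(\partial P)$. It preserves the genus, and $w(T)=w(P)w(M)$.

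Every non-empty word is the boundary of a patch. Indeed, a triangle with two sides glued has boundary length one, and attaching a triangle adds one to the length. Attaching a $2$-gon made of two triangles sets the spin of a side to either value. In particular, the total weight $W(\omega)$ of the planar maps in $\cM(\omega)$ is finite.

We consider functions $C$ on cyclic words with $C(\emptyset)=0$ such that, for every spin $\sigma$ and word $\omega$,
\begin{equation}\label{eq:tutte}
C(\sigma\omega)=\sum_\tau G_{\sigma\tau}\Big(\lambda_\tau C(\tau\tau\omega)+\sum_{\omega=\omega_1\tau\omega_2}\big(C(\omega_1)W(\omega_2)+W(\omega_1)C(\omega_2)\big)\Big).
\end{equation}

\begin{lem}\label{lem:unique}
A solution of \eqref{eq:tutte} is determined by its values on words of length two.
\end{lem}

\begin{proof}
By linearity, suppose these values vanish. Taking $\omega=\emptyset$ shows that $C$ vanishes on single letters. Suppose that $C$ vanishes on words shorter than $L$, where $L\ge3$. For $\omega$ of length at most $L-1$ the inner sum is zero, and inverting $G$ gives
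\begin{equation}\label{eq:reduce}
\kappa\lambda_\pm C({\pm}{\pm}\,\omega)=C({\pm}\,\omega)-c\,C({\mp}\,\omega).
\end{equation}
Hence $C$ vanishes on cyclic words of length $L$ with two equal adjacent letters.

It remains to treat an alternating word ${+}{-}{+}\,\omega'$ of length $L$. Taking $\omega={+}{+}\,\omega'$ in \eqref{eq:reduce} gives $C({+}{+}{+}{+}\,\omega')=0$. Taking $\omega={+}\,\omega'{+}$ gives a rotation of that word on the left, and $-c\,C({+}{-}{+}\,\omega')$ on the right. This completes the induction.
\end{proof}

Let $X_P(T)$ be the number of choices of the root of $T$ for which $P\subset T$.

\begin{prop}\label{prop:density}
There is a non-negative solution $C$ of \eqref{eq:tutte}, depending only on $(\theta,\beta,h)$, such that for every patch $P$ we have $X_P/6n\to w(P)C(\partial P)$ in probability under $\PP_n^+$.
\end{prop}

\begin{proof}
Fix a patch $P_0$, and add $X=X_{P_0}$ to the index as a further coordinate. For a map with external faces, $X$ counts the copies of $P_0$ formed by its triangles. We have $X\le3f$. Each triangle has at most three neighbours, so changing a bounded number of triangles and gluings changes $X$ by a bounded amount.

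There are still polynomially many indices, so it suffices to identify the limit of $X/6n$ along a likely sequence of extended indices. The proof of Lemma~\ref{lem:ekeland} applies unchanged, and gives a peak of slope $A$ within $o(n)$ of that sequence. Define $\varphi_l$ by \eqref{eq:weight}, and regard it as a function of a map through its extended index. The bounds \eqref{eq:apriori}, \eqref{eq:decay} and \eqref{eq:shift} remain valid. Put
\[
\Gamma_l=\sum_Tw(T)\varphi_l(T),\quad
\QQ_l(T)=\frac{w(T)\varphi_l(T)}{\Gamma_l},\quad
C_l(\omega)=\frac1{\Gamma_l}\sum_{M\in\cM(\omega)}w(M)\varphi_l(M),
\]
where $T$ ranges over all Ising triangulations. By \eqref{eq:decay}, for each $\eta>0$ the index under $\QQ_l$ lies within $\eta k_l^{1/2}$ of $\bi_l$, except on an event whose contribution to every moment tends to zero.

Filling the external face with a fixed patch $P$ preserves the genus, and changes $\varphi_l$ by a factor $1+o(1)$ uniformly. So
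\begin{equation}\label{eq:fill}
w(P)\,C_l(\partial P)=(1+o(1))\,\QQ_l(P\subset T).
\end{equation}
Thus each $C_l(\omega)$ is bounded, and along a subsequence $C_l$ converges pointwise to a function $C$ on cyclic words. By \eqref{eq:decay}, $C(\emptyset)=0$. The same comparison shows that the generating series of $\cM(\omega)$ by extended index is tame, with $\Gamma_l$ in place of $\Lambda_l$. Its image under $\cD$ is $C(\omega)$, and its planar part is $W(\omega)$.

We check that $C$ solves \eqref{eq:tutte}. Delete the edge along the first side of the external face of a map $M\in\cM(\sigma\omega)$. There are three cases.
\begin{itemize}
\item The other side belongs to a triangle of spin $\tau$. We get a map in $\cM(\tau\tau\omega)$ of the same genus. This case contributes $G_{\sigma\tau}\lambda_\tau C(\tau\tau\omega)$ in the limit.
\item The other side is the letter $\tau$ in $\omega=\omega_1\tau\omega_2$, and the deletion disconnects $M$. We get a pair in $\cM(\omega_1)\times\cM(\omega_2)$. Their indices add up to that of $M$, except that $d$ may drop by one. By the proof of Lemma~\ref{lem:product}, this case contributes $G_{\sigma\tau}(C(\omega_1)W(\omega_2)+W(\omega_1)C(\omega_2))$.
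\item The other side is external and the map stays connected. We get a map with two external faces, whose genus is smaller by one. Fill both faces with fixed patches. This gives, injectively, a triangulation $T$ with a second marked side, and $w(M)\varphi_l(M)\le Kw(T)\varphi_l(T)/(k(T)+1)^2$. The contribution is at most $K\,\EE_{\QQ_l}[f/(k+1)^2]$, which tends to $0$.
\end{itemize}

Next we identify $C$. Apart from one trivial map, collapsing the external face is a bijection from $\cM(\sigma\tau)$ to Ising triangulations. Hence
\[
C(\sigma\tau)=\sum_{\sigma',\tau'}\pi_{\sigma'\tau'}\frac{G_{\sigma\sigma'}G_{\tau\tau'}}{G_{\sigma'\tau'}},
\]
where $\pi$ is the limiting law under $\QQ_l$ of the spins on the two sides of the root edge. The measure $\QQ_l$ is invariant under uniform rerooting, so Corollary~\ref{cor:likely} gives
\[
\pi_{+-}=\pi_{-+}=\frac{\zeta}{6\nu},\qquad\pi_{\pm\pm}=\frac{3\nu_\pm-\zeta}{6\nu}.
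\]
By Lemma~\ref{lem:unique}, $C$ does not depend on $P_0$, on the likely sequence, or on the subsequence.

By rerooting again, $\QQ_l(P_0\subset T)=\EE_{\QQ_l}[X/3f]$. This differs by $o(1)$ from the value of $X/6n$ along the likely sequence. Now \eqref{eq:fill} completes the proof.
\end{proof}

\subsection{Peeling}

We build the limit by the edge peeling process of Budd \cite{Bud}.

\begin{proof}[Proof of Theorem~\ref{thm:local}]
By Proposition~\ref{prop:density}, $\PP_n^+(P\subset T)\to w(P)C(\partial P)$ for every patch $P$. We record two consequences. First, $\sum_\tau\lambda_\tau C(\tau\tau\tau)=1$. Second, a patch with boundary $\omega$ can be extended to one with boundary $\sigma\tau\omega$ by adding eight triangles, so
\begin{equation}\label{eq:ratio}
C(\sigma\tau\omega)\le K\,C(\omega)\qquad\text{for all }\sigma,\tau\text{ and all }\omega\ne\emptyset.
\end{equation}

Define a Markov chain $(P_j)$ on patches. It starts from a single triangle, which has spin $\tau$ with probability $\lambda_\tau C(\tau\tau\tau)$. At each step, take the oldest corner that lies at a boundary vertex, breaking ties by a fixed rule. Choose the boundary side that ends at this vertex. The possible moves are to attach a new triangle to this side, or to glue it to another boundary side and fill one of the two resulting holes with a planar map. The chain moves from $P$ to such a patch $P'$ with probability
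\[
\frac{w(P')C(\partial P')}{w(P)C(\partial P)}.
\]
These probabilities sum to one by \eqref{eq:tutte}. Since $C(\emptyset)=0$, the boundary never disappears.

If the boundary has length at most two, then the next step adds a triangle. Otherwise, by \eqref{eq:ratio}, the two sides at the chosen vertex are glued with probability at least $c/K$, which makes the vertex internal. So almost surely every vertex eventually becomes internal. The union of the patches is therefore a locally finite triangulation without boundary. It is an increasing union of open discs, and hence is a triangulation of the plane. Call its law $\TT$.

For fixed $j$, the possible values $P$ of $P_j$ have probabilities $w(P)C(\partial P)$, which sum to one. The corresponding events $P\subset T$ are disjoint when $T$ has positive genus, and their $\PP_n^+$-probabilities converge to the same numbers. For any radius, $P_j$ determines the ball of that radius with probability tending to one as $j\to\infty$. Hence $\PP_n^+$ converges locally to $\TT$. Each event $P\subset T$ is determined by a ball, so its $\TT$-probability is $w(P)C(\partial P)$. Thus $\TT$ is spatial Markov.

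This finishes the case $h>0$. If $h=0$ and $\beta\le\beta_c$, then $\nu_+=\nu_-$, so $C$ is invariant under the spin flip by Lemma~\ref{lem:unique}. Proposition~\ref{prop:density} then holds under $\PP_n$ as well, and $\PP_n\to\TT$. If $h=0$ and $\beta>\beta_c$, then $\PP_n(f_+=f_-)\to0$, so $\PP_n\to\frac12(\TT+\TT^-)$. In this case the root spin has mean $m(\beta)>0$ under $\TT$, so $\TT\ne\TT^-$.
\end{proof}

\subsection{Half planes and beyond}

Conditioning $\TT$ on a patch whose boundary is a word of $L$ plus signs gives an infinite Ising triangulation of the $L$-gon. We expect it to converge as $L\to\infty$ to an Ising analogue of the hyperbolic half planar maps of \cite{AR}, but we have not proved this. We also leave open the endpoints $\theta=0$ and $\theta=1/2$, and the subexponential factor in Theorem~\ref{thm:free}. The limit $\theta\to0$ near the critical temperature is of particular interest, since the order of the transition changes there.

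\end{document}
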